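\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\EHZ{\mathrm{EHZ}}
\def\HZ{\mathrm{HZ}}
\def\SH{\mathrm{SH}}
\def\Gr{\mathrm{Gr}}
\def\ep{\varepsilon}
\def\ph{\varphi}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\av}{av}

\begin{document}
\pagestyle{plain}

\title{Gromov width of pinched convex bodies and a polar form of Viterbo's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Gromov width of a convex body in $T^*\R^n$ equals its Ekeland-Hofer-Zehnder capacity if the Hessian of its squared gauge function is pinched in the ratio $3/2$. The constant does not depend on $n$. For bodies with a cyclic symmetry, including centrally symmetric bodies, an upper bound on the Hessian alone is sufficient. We also prove a sharp, affine invariant upper bound for the capacity of an arbitrary convex body. For $K=-K$ it reads $c_{\EHZ}(K)^n\vol(K^\circ)\le \pi^{2n}/n!$.
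\end{abstract}

\maketitle

\section{Introduction}

\subsection{Capacities of convex bodies}

Let us identify $T^*\R^n$ with the Euclidean space $\R^{2n}$. Let $\omega=\sum_i dp_i\wedge dq_i$, and let $J$ be the orthogonal complex structure with $\omega(x,y)=Jx\cdot y$. A \textit{convex body} is a compact convex set with nonempty interior. For a convex body $K$, we denote its support function by $h_K$. If the origin is an interior point, we denote its gauge function by $j_K$ and its polar body by $K^\circ$.

The \textit{Gromov width} $c_{\Gr}(K)$ is the supremum of $\pi r^2$ over the radii $r$ of balls which embed symplectically into $K$. The \textit{Ekeland-Hofer-Zehnder capacity} $c_{\EHZ}(K)$ is the least action of a closed characteristic on $\partial K$ when $\partial K$ is smooth, and it extends continuously to all convex bodies. One has
\[
c_{\Gr}(K)\le c_{\EHZ}(K)=c_{\HZ}(K)=c_{\SH}(K).
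\]
The equality with the Hofer-Zehnder capacity $c_{\HZ}$ is proved in \cite{HZ}. The equality with the symplectic homology capacity $c_{\SH}$ is due to Irie \cite{Irie} and Abbondandolo-Kang \cite{AK}. Irie's work was motivated by the conjecture that all normalized capacities agree on convex bodies (Conjecture 1.6 of \cite{Irie}). That conjecture predicts
\begin{equation}\label{strong}
c_{\Gr}(K)=c_{\EHZ}(K),
\end{equation}
which in turn implies the inequality conjectured by Viterbo \cite{Viterbo}:
\begin{equation}\label{weak}
c_{\EHZ}(K)^n\le n!\vol(K).
\end{equation}

Haim-Kislev and Ostrover \cite{HKO} found a convex body which violates (\ref{weak}), and hence (\ref{strong}). Two questions remain: for which bodies do (\ref{strong}) and (\ref{weak}) hold, and which sharp inequality can take the place of (\ref{weak}) for all convex bodies?

Concerning the first question, (\ref{strong}) holds for bodies invariant under the circle action $e^{Jt}$ (see \cite{GHR}). It also holds for Lagrangian products of a centrally symmetric body with its polar \cite{OpenAI}. Chaidez-Tanny \cite{CT} proved (\ref{weak}) for bodies in $\R^4$ invariant under the quaternion group. Near the round ball, (\ref{weak}) was proved in \cite{ABHS} for $n=2$ and in \cite{AB} for all $n$. The equality (\ref{strong}) near the ball was proved by Edtmair \cite{Edtmair} for $n=2$, and by Abbondandolo-Benedetti-Edtmair \cite{ABE} on a $C^2$-neighborhood for each $n$. To our knowledge, neither an explicit size nor a size independent of $n$ has been obtained for this neighborhood.

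Concerning the second question, (\ref{weak}) holds up to a factor $C^n$ by Artstein-Avidan-Milman-Ostrover \cite{AMO}. A sharp bound in terms of the mean width was proved by Artstein-Avidan and Ostrover \cite{AO}; see also \cite{AhnKerman}. Unlike the volume, the mean width is not invariant under linear symplectic maps.

\subsection{Main results}

Our answer to the first question is a pinching theorem.

\begin{defn}
For a convex body $K$ with the origin in its interior, let
\[
H_K:=\frac{c_{\EHZ}(K)}{2\pi}\,j_K^2 .
\]
For any function $H$ on $\R^{2n}$, we write $\nabla^2H\ge m$ if $H-m|x|^2/2$ is convex, and $\nabla^2H\le\kappa$ if $\kappa|x|^2/2-H$ is convex.
\end{defn}

The function $H_K$ does not change when $K$ is rescaled, and it equals $|x|^2/2$ for a ball centered at the origin.

\begin{thm}\label{pinching}
Let $K\subset T^*\R^n$ be a convex body with the origin in its interior. Suppose that one of the following conditions holds:
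\begin{enumerate}
\item[(i):] $m\le \nabla^2H_K\le \frac32 m$ for some $m>0$.
\item[(ii):] $\frac23\le\nabla^2H_K\le\frac43$.
\item[(iii):] $K=-K$ and $\nabla^2H_K\le\frac{13}{12}$.
\item[(iv):] $e^{2\pi J/N}K=K$ and $\nabla^2H_K\le \frac N2$ for some integer $N\ge3$.
\end{enumerate}
Then $c_{\Gr}(K)=c_{\EHZ}(K)=c_{\HZ}(K)=c_{\SH}(K)$. In particular, $K$ satisfies (\ref{weak}).
\end{thm}

Condition (i) can be checked on $j_K^2$, without knowing the capacity. Conditions (iii) and (iv) contain no lower curvature bound. They allow bodies which have flat faces or are arbitrarily long, and such bodies lie outside the scope of the $C^2$-local results. For example, (iii) applies to every centrally symmetric body once a sufficiently large ball has been added to it. Below, $d\theta$ is the uniform probability measure on $S^{2n-1}$.

\begin{cor}\label{firey}
Let $L=-L$ be any convex body in $T^*\R^n$, and define $L_r$ by $h_{L_r}(\xi)^2=h_L(\xi)^2+r^2|\xi|^2$. If $r^2\ge 12\int_{S^{2n-1}}h_L^2\,d\theta$, then
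\[
c_{\Gr}(L_r)=c_{\EHZ}(L_r)\ge c_{\EHZ}(L)+\pi r^2 .
\]
\end{cor}

Our answer to the second question requires no assumption on the body. Let $w_K(\theta):=h_K(\theta)+h_K(-\theta)$ denote the width of $K$ in the direction $\theta$.

\begin{thm}\label{polar}
For any convex body $K\subset T^*\R^n$,
\begin{equation}\label{affine_width}
c_{\EHZ}(K)\le\frac{\pi}{4}\Big(\int_{S^{2n-1}}w_K^{-2n}\,d\theta\Big)^{-1/n}.
\end{equation}
In particular, if $K=-K$ then $c_{\EHZ}(K)^n\vol(K^\circ)\le\pi^{2n}/n!$. Equality holds for all linear symplectic images of balls.
\end{thm}

The integral in (\ref{affine_width}) is a constant multiple of $\vol((K-K)^\circ)$. Thus, like the volume, it is invariant under all volume preserving affine maps. By Jensen's inequality, (\ref{affine_width}) implies
\[
c_{\EHZ}(K)\le\frac\pi4\Big(\int_{S^{2n-1}}w_{TK}\,d\theta\Big)^2
\]
for every $T\in \mathrm{SL}(2n,\R)$, symplectic or not. The case $T=\mathrm{id}$ is the inequality of \cite{AO}.

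\begin{rem}\label{limits}
Whether (\ref{weak}) holds for all centrally symmetric bodies is Question 1 of \cite{HKO}. We do not settle this question. Theorem \ref{pinching} (iii) answers it, in every dimension, under a one-sided curvature bound. Theorem \ref{polar} proves unconditionally the inequality which a positive answer would yield when combined with the Blaschke-Santal\'o inequality. We do not claim that the constants in Theorem \ref{pinching} are optimal, and we do not study the cylindrical capacity.
\end{rem}

\begin{rem}
The general strategy for Theorem \ref{pinching} is that of \cite{AB,ABE}, which builds on Bottkol \cite{Bottkol}: one constructs a family of approximate periodic orbits, and then applies a deformation argument. We obtain the family globally from the saddle point reduction of Amann-Zehnder \cite{AZ}. For this family the error term of the deformation is given by an exact formula, which involves only two derivatives of the Hamiltonian and can be estimated independently of $n$.

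The proof of Theorem \ref{polar} is modeled on the symmetrization proofs of the Blaschke-Santal\'o inequality \cite{MP,AKM}, with Lagrangian subspaces in place of lines. The resulting functional inequality (Proposition \ref{functional}) is close in spirit to the inequalities for several functions of Nakamura-Tsuji \cite{NT}, which we do not use.
\end{rem}

\subsection{Structure of this paper}

Section 2 fixes notation and recalls Clarke's formula for the capacity. In Section 3 we state the core result, Theorem \ref{core}, which compares a convex Hamiltonian with the harmonic oscillator. Its proof occupies Section 4. Theorem \ref{pinching} and Corollary \ref{firey} are deduced in Section 5. Section 6, which depends only on Section 2, contains the proof of Theorem \ref{polar}.

\section{Loops and Clarke's formula}

Let $S^1:=\R/2\pi\Z$ and $\av f:=\frac1{2\pi}\int_{S^1}f\,dt$. Every $y\in L^2(S^1,\R^{2n})$ has a Fourier expansion
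\[
y(t)=\sum_{k\in\Z}e^{Jkt}y_k\qquad(y_k\in\R^{2n}),
\]
and $\av(y\cdot y')=\sum_ky_k\cdot y'_k$. If $y$ is of class $H^1$, then $(-J\dot y)_k=ky_k$. For $\xi\in L^2(S^1,\R^{2n})$ with $\xi_0=0$, let
\[
Q(\xi):=\frac12\sum_{k\ne0}\frac{|\xi_k|^2}{k}.
\]
If $x$ is a loop with $\dot x=J\xi$, then $2\pi Q(\xi)=\frac12\int_{S^1}\omega(x,\dot x)\,dt$ is the symplectic action of $x$. Reversing time changes the sign of $Q$.

We use two known facts about $c_{\EHZ}$. The first is Clarke's dual formula (\cite{Clarke}; see also Section 1.5 of \cite{HZ}, and \cite{AO}). For any convex body $K$ with the origin in its interior,
\begin{equation}\label{clarke}
c_{\EHZ}(K)=\pi\inf\Big\{\frac{\av h_K(\xi)^2}{2Q(\xi)}\ \Big|\ \xi\in L^2,\ \xi_0=0,\ Q(\xi)>0\Big\}.
\end{equation}
The second is the Brunn-Minkowski inequality of \cite{AO}:
\begin{equation}\label{BM}
c_{\EHZ}(K+K')^{1/2}\ge c_{\EHZ}(K)^{1/2}+c_{\EHZ}(K')^{1/2}.
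\end{equation}

Let $H^*(\xi):=\sup_x(\xi\cdot x-H(x))$ be the Legendre dual of a convex function $H$. We consider the following condition:
\begin{itemize}
\item[(C):] $\av H^*(\xi)\ge Q(\xi)$ for every $\xi\in L^2(S^1,\R^{2n})$ with $\xi_0=0$.
\end{itemize}
Since $H_K^*=\pi h_K^2/(2c_{\EHZ}(K))$, the formula (\ref{clarke}) shows that $H_K$ satisfies (C).

\section{Comparison with the harmonic oscillator}

Let $N\ge1$ be an integer and $0\le m<1\le\kappa$. Let
\[
\Lambda:=\{k\in\Z\mid k\equiv1 \ (\mathrm{mod}\ N),\ k\ne1\},
\]
and assume $\Lambda\cap[m,\kappa]=\emptyset$. We set
\[
\mu:=1-m,\qquad \nu:=\kappa-1,\qquad D:=\frac{\kappa-m}2,\qquad g_k:=(k-m)(k-\kappa).
\]
Note that $g_k>0$ for $k\in\Lambda$. Define positive numbers $\rho,\tau,\sigma$ by
\[
\rho^2:=\sum_{k\in\Lambda}\frac{D^2}{g_k},\qquad
\tau^2:=\sum_{k\in\Lambda}\frac{D^2}{(k-1)^2g_k},\qquad
\sigma:=\max_{k\in\Lambda}\frac{D^2}{g_k}.
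\]

\begin{defn}
Such a triple $(N,m,\kappa)$ is \textit{admissible} if
\[
2\rho^2+\sigma<1\qquad\text{and}\qquad 2\mu\tau+\rho\le1 .
\]
\end{defn}

\begin{thm}\label{core}
Let $(N,m,\kappa)$ be admissible. Suppose that $H\in C^\infty(\R^{2n})$ is invariant under $e^{2\pi J/N}$ and satisfies $m\le\nabla^2H\le\kappa$ and (C). Then there exists a symplectomorphism $\psi$ of $\R^{2n}$ such that
\[
H(\psi(x))\le |x|^2/2\qquad(\forall x\in\R^{2n}).
\]
\end{thm}

No homogeneity of $H$ is assumed. The triples we need are the following.

\begin{lem}\label{triples}
The triples $(1,\frac23,\frac43)$, $(1,\frac89,\frac32)$, $(2,0,\frac{13}{12})$, and $(N,0,\frac N2)$ for $N\ge3$, are admissible.
\end{lem}

\begin{proof}
In each case $\Lambda\cap[m,\kappa]=\emptyset$ and $\lambda:=\max\{\mu,\nu\}<N$. For $l\in N\Z_{>0}$ we have $g_{1\pm l}=(l\pm\mu)(l\mp\nu)$, so
\begin{equation}\label{pair}
\frac1{g_{1+l}}+\frac1{g_{1-l}}=\frac{2(l^2-\mu\nu)}{(l^2-\mu^2)(l^2-\nu^2)}\le\frac2{l^2-\lambda^2}.
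\end{equation}
We also use $\sum_{j\ge1}2/(j^2-s^2)=s^{-2}-\pi s^{-1}\cot\pi s$ for $0<s<1$. This sum equals $9-\sqrt3\pi$ for $s=1/3$, and $4$ for $s=1/2$.
\begin{itemize}
\item For $(1,\frac23,\frac43)$ we have $\mu=\nu=D=1/3$ and $\sigma=1/8$. Moreover
\[
\rho^2=1-\frac{\sqrt3\pi}9<0.396,\qquad \tau^2=9-\sqrt3\pi-\frac{\pi^2}3<0.27 .
\]
Thus $2\rho^2+\sigma<0.92$ and $2\mu\tau+\rho<0.35+0.63<1$.
\item For $(1,\frac89,\frac32)$ we have $\mu=1/9$, $\lambda=1/2$ and $D=11/36$. By (\ref{pair}), $\tau\le\rho\le11/18$. The smallest $g_k$ is $g_2=5/9$, so $\sigma<0.17$. Thus $2\rho^2+\sigma<0.92$ and $2\mu\tau+\rho<0.75$.
\item For $(2,0,\frac{13}{12})$ we have $\mu=\lambda=1$ and $D=13/24$. By (\ref{pair}), $\rho\le D$ and
\[
\tau^2\le D^2\sum_{j\ge1}\frac2{4j^2(4j^2-1)}=D^2\Big(1-\frac{\pi^2}{12}\Big)<(0.4214\,D)^2 .
\]
The smallest $g_k$ is $g_{-1}=25/12$, so $\sigma<0.15$. Thus $2\rho^2+\sigma<0.74$ and $2\mu\tau+\rho<1.8428\,D<1$.
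\item For $(N,0,\frac N2)$ we have $\mu=1$, $\lambda\le N/2$ and $D=N/4$. By (\ref{pair}), $\rho\le1/2$ and $\tau\le\rho/N\le1/6$. Since $g_k\ge N^2/2$ on $\Lambda$, we have $\sigma\le1/8$. Both conditions follow. \qedhere
\end{itemize}
\end{proof}

\section{Proof of Theorem \ref{core}}

The plan is as follows. For each $a\in\R^{2n}$ we find a loop which solves Hamilton's equation up to a harmonic forcing term $e^{Jt}b(a)$ (Section 4.1). The vector field $b$ is the gradient of the action $S$ of these loops, and (C) implies $S\ge|b|^2/2\mu$ (Section 4.2). Evaluation at $t=0$ identifies the parameter space with phase space. Averaging $\omega$ over time shifts then produces a symplectic form with a Hamiltonian circle action (Section 4.3). Finally, we join the two forms by Moser's method (Section 4.4). Along the Moser flow the Hamiltonian grows at the rate $S$, up to an error quadratic in $b$, and admissibility guarantees that $S$ dominates the error.

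\subsection{A family of forced orbits}

\begin{lem}\label{family}
For each $a\in\R^{2n}$ there is a unique pair of a vector $b=b(a)$ and an $H^1$-loop $y=y^a$ of the form $y(t)=e^{Jt}a+\sum_{k\in\Lambda}e^{Jkt}y_k$ such that
\begin{equation}\label{forced}
-J\dot y=\nabla H(y)+e^{Jt}b .
\end{equation}
Both $b(a)$ and $y^a(t)$ are smooth in all variables. For every $s\in\R$,
\begin{equation}\label{equivariance}
y^{e^{Js}a}(t)=y^a(t+s),\qquad b(e^{Js}a)=e^{Js}b(a).
\end{equation}
\end{lem}

\begin{proof}
A loop has all its modes in $\Lambda\cup\{1\}$ if and only if $y(t+2\pi/N)=e^{2\pi J/N}y(t)$. By the invariance of $H$, this property passes from $y$ to $\nabla H(y)$.

Let $c:=(m+\kappa)/2$ and $G(x):=\nabla H(x)-cx$. The map $G$ is $D$-Lipschitz. The first mode of (\ref{forced}) merely defines $b$, and the other modes read
\[
y_k=(k-c)^{-1}G(y)_k\qquad(k\in\Lambda).
\]
Since $\min_{k\in\Lambda}|k-c|>D$, this is the fixed point equation of a contraction on the space of $L^2$-loops with modes in $\Lambda$. Hence there is a unique solution, and it is of class $H^1$.

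The same map is smooth on continuous loops and depends smoothly on $a$. Its derivative is compact, because it factors through $H^1$. The derivative has no eigenvalue $1$, because it is a contraction for the $L^2$-norm. By the implicit function theorem, $y^a(0)$ and $b(a)$ are smooth in $a$. Then (\ref{forced}) shows that $y^a(t)$ is smooth in $(a,t)$. Finally, (\ref{equivariance}) follows from uniqueness.
\end{proof}

Let us regard each $y_k$ as a function of $a$, and define maps $Y,W:\R^{2n}\to\R^{2n}$ by
\[
Y(a):=y^a(0)=a+\sum_{k\in\Lambda}y_k,\qquad W(a):=\sum_{k\in\Lambda}\frac{J^{-1}y_k}{k-1}.
\]
Both are smooth. We write $P:=dY$.

\begin{lem}\label{estimates}
At every point $a$, and for all tangent vectors $\zeta,\zeta'$, the following hold:
\begin{enumerate}
\item[(i):] $|P\zeta-\zeta|\le\rho|\zeta|$. In particular, $Y$ is a diffeomorphism of $\R^{2n}$.
\item[(ii):] $|dW(\zeta)|\le\tau|\zeta|$.
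\item[(iii):] $\big|\sum_{k\in\Lambda}\omega(dy_k(\zeta),dy_k(\zeta'))\big|\le\sigma|\zeta||\zeta'|$.
\item[(iv):] $db(\zeta)\cdot\zeta\le\mu|\zeta|^2$ and $|db(\zeta)|\le\max\{\mu,\nu\}|\zeta|$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\eta(t)$ be the derivative of $y^a(t)$ in the direction $\zeta$, and let $M(t):=\nabla^2H(y^a(t))$. Differentiating (\ref{forced}), we obtain
\[
\eta_1=\zeta,\qquad (M\eta)_1=\zeta-db(\zeta),\qquad (M\eta)_k=k\eta_k\quad(k\in\Lambda).
\]
Since $m\le M\le\kappa$, we have $(M\eta-m\eta)\cdot(\kappa\eta-M\eta)\ge0$ for every $t$. Averaging over $t$ gives
\[
\sum_{k\in\Lambda}g_k|\eta_k|^2\le(\mu\zeta-db(\zeta))\cdot(\nu\zeta+db(\zeta)).
\]
Since $D=(\mu+\nu)/2$, this is equivalent to
\begin{equation}\label{key}
\sum_{k\in\Lambda}g_k|\eta_k|^2+\Big|db(\zeta)-\frac{\mu-\nu}2\zeta\Big|^2\le D^2|\zeta|^2 .
\end{equation}
The inequalities (i), (ii) and (iii) follow from the first term of (\ref{key}) and the Cauchy-Schwarz inequality, and (iv) follows from the second term. Since $\rho<1$, the map $Y-\mathrm{id}$ is a contraction, so $Y$ is a diffeomorphism.
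\end{proof}

\subsection{The action of the forced orbits}

Let us define $S\in C^\infty(\R^{2n})$ by
\[
S(a):=\av\Big(\frac12\,\omega(y^a,\dot y^a)-H(y^a)\Big)
=\frac{|a|^2}2+\frac12\sum_{k\in\Lambda}k|y_k|^2-\av H(y^a).
\]

\begin{lem}\label{slack}
$\nabla S=b$ and $S\ge|b|^2/2\mu$.
\end{lem}

\begin{proof}
With $\eta$ as in the previous proof, (\ref{forced}) gives
\[
dS(\zeta)=\av\big((-J\dot y-\nabla H(y))\cdot\eta\big)=b\cdot\zeta .
\]

Next we show that $S\ge0$. Let $\xi:=\nabla H(y)$. Then $\xi_1=a-b$ and $\xi_k=ky_k$ for $k\in\Lambda$, and all other modes vanish. In particular $\xi_0=0$. Let $A:=\sum_{k\in\Lambda}k|y_k|^2$. The identity $H(y)=\xi\cdot y-H^*(\xi)$ and (C) imply
\[
\av H(y)\le \big(A+(a-b)\cdot a\big)-\frac12\big(A+|a-b|^2\big)=\frac12\big(A+|a|^2-|b|^2\big).
\]
Hence $S\ge|b|^2/2\ge0$.

By Lemma \ref{estimates} (iv) we have $\nabla^2S\le\mu$. Therefore
\[
0\le S\big(a-b(a)/\mu\big)\le S(a)-|b(a)|^2/2\mu .\qedhere
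\]
\end{proof}

\subsection{Averaging the symplectic form}

Let $R(a):=Ja$ be the generator of the circle action on the parameter space. On this space we define
\[
\omega_0:=Y^*\omega,\qquad E_0:=H\circ Y,\qquad \vartheta:=b\cdot dY,\qquad \beta:=b\cdot dW .
\]
For $s\in[0,1]$, let
\[
\omega_s:=\omega_0+s\,d\beta,\qquad E_s:=E_0+s\big(S+\beta(R)\big).
\]

\begin{lem}\label{identities}
\begin{enumerate}
\item[(i):] $i_R\omega_s=-dE_s-(1-s)\vartheta$.
\item[(ii):] $\omega_1$ is invariant under the circle action, and $\omega_1=\omega+\sum_{k\in\Lambda}y_k^*\omega$.
\item[(iii):] $E_1(0)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
By (\ref{equivariance}) and (\ref{forced}), $PR=\dot y(0)=J\nabla H(Y)+Jb$. Hence
\begin{equation}\label{iR}
i_R\omega_0=-dE_0-\vartheta .
\end{equation}
By (\ref{equivariance}) again, $y_k(e^{Jt}a)=e^{Jkt}y_k(a)$. Thus
\begin{equation}\label{rotated_beta}
(e^{Jt})^*\beta=\sum_{k\in\Lambda}b\cdot\frac{e^{J(k-1)t}J^{-1}dy_k}{k-1}.
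\end{equation}
We may differentiate term by term, since $\sum_k|dy_k(\zeta)|<\infty$ by (\ref{key}). Using $dS=b\cdot da$, we obtain
\begin{equation}\label{Lbeta}
L_R\beta=\sum_{k\in\Lambda}b\cdot dy_k=\vartheta-dS .
\end{equation}
Now (i) follows from (\ref{iR}), (\ref{Lbeta}) and $i_Rd\beta=L_R\beta-d(\beta(R))$.

By (i), $i_R\omega_1$ is exact, so $\omega_1$ is invariant and equals its average over the circle action. The average of $\beta$ vanishes by (\ref{rotated_beta}). Hence $\omega_1$ is the average of $\omega_0$. This average is the pullback of $\omega$ by $a\mapsto y^a(t)$, averaged over $t$, and Parseval's identity gives (ii).

By (\ref{equivariance}), the loop $y^0$ is constant. Thus $S(0)=-H(Y(0))=-E_0(0)$. Together with $R(0)=0$, this proves (iii).
\end{proof}

Let $I:=P^{-1}JP$. This complex structure tames all the forms $\omega_s$:

\begin{lem}\label{taming}
There exists $\ep_0>0$ such that
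\[
\omega_s(\zeta,I\zeta)\ge(1-s)|P\zeta|^2+s\,\ep_0|\zeta|^2
\]
at every point, for every $\zeta$ and every $s\in[0,1]$.
\end{lem}

\begin{proof}
We have $\omega_s=(1-s)\omega_0+s\omega_1$ and $\omega_0(\zeta,I\zeta)=|P\zeta|^2$, so it suffices to treat $s=1$. Let $\zeta':=I\zeta$. From $P\zeta'=JP\zeta$ and Lemma \ref{estimates} (i) we obtain
\[
|\zeta'-J\zeta|\le\rho(|\zeta|+|\zeta'|),\qquad |\zeta'|\ge\frac{1-\rho}{1+\rho}|\zeta| .
\]
The first inequality gives
\begin{align*}
2\omega(\zeta,\zeta')&=|\zeta|^2+|\zeta'|^2-|\zeta'-J\zeta|^2\\
&\ge(1-\rho^2)(|\zeta|^2+|\zeta'|^2)-2\rho^2|\zeta||\zeta'|\ge2(1-2\rho^2)|\zeta||\zeta'| .
\end{align*}
By Lemma \ref{identities} (ii) and Lemma \ref{estimates} (iii), it follows that
\[
\omega_1(\zeta,\zeta')\ge(1-2\rho^2-\sigma)|\zeta||\zeta'|.
\]
The constant is positive by admissibility.
\end{proof}

\subsection{End of the proof}

\textbf{Step 1.}
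By Lemma \ref{taming}, each $\omega_s$ is symplectic. Define vector fields $Z_s$ by $i_{Z_s}\omega_s=-\beta$. Evaluating this equation on $IZ_s$ and using Lemma \ref{estimates} (i) and (ii), we obtain
\begin{equation}\label{Zbound}
(1-s)|PZ_s|^2+s\,\ep_0|Z_s|^2\le\tau|b||IZ_s|\le\frac{\tau}{1-\rho}|b||PZ_s| .
\end{equation}
In particular, $|Z_s|\le C|b|$ for a constant $C$ independent of $s$ and $a$. Since $b$ is Lipschitz, $(Z_s)_s$ generates a global isotopy $(\ph_s)_{0\le s\le1}$. By the definition of $Z_s$, this isotopy satisfies $\ph_s^*\omega_s=\omega_0$.

\textbf{Step 2.}
We claim that $E_1\circ\ph_1\ge E_0$. By Lemma \ref{identities} (i),
\[
dE_s(Z_s)=-\omega_s(R,Z_s)-(1-s)\vartheta(Z_s)=-\beta(R)-(1-s)\,b\cdot PZ_s .
\]
The term $\beta(R)$ cancels against the same term in $\partial_sE_s$, and we obtain the exact formula
\[
\frac{d}{ds}(E_s\circ\ph_s)=\big(S-(1-s)\,b\cdot PZ_s\big)\circ\ph_s .
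\]
By (\ref{Zbound}), $(1-s)|PZ_s|\le\tau|b|/(1-\rho)$. Thus Lemma \ref{slack} and admissibility give
\[
S-(1-s)\,b\cdot PZ_s\ge\Big(\frac1{2\mu}-\frac\tau{1-\rho}\Big)|b|^2\ge0 .
\]
This proves the claim.

\textbf{Step 3.}
It remains to identify $(\omega_1,E_1)$ with $(\omega,|x|^2/2)$. The closed form $\omega_1-\omega$ is invariant under the circle action, and its norm is at most $\sigma<1$. Hence its radial primitive
\[
\alpha_a:=\int_0^1u\,(\omega_1-\omega)_{ua}(a,\,\cdot\,)\,du
\]
is invariant and satisfies $|\alpha_a|\le|a|$. The forms $\omega+s\,d\alpha$, $0\le s\le1$, are invariant and take values at least $(1-\sigma)|\zeta|^2$ on $(\zeta,J\zeta)$. The corresponding Moser vector field is therefore invariant, grows at most linearly, and vanishes at the origin. Its flow yields a diffeomorphism $\chi$ which commutes with $e^{Jt}$ and satisfies $\chi(0)=0$ and $\chi^*\omega_1=\omega$.

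Pulling back $i_R\omega_1=-dE_1$ by $\chi$, we get $d(E_1\circ\chi)=d(|x|^2/2)$. By Lemma \ref{identities} (iii), $E_1\circ\chi=|x|^2/2$.

Finally, let $\psi:=Y\circ\ph_1^{-1}\circ\chi$. Then $\psi^*\omega=\chi^*\omega_1=\omega$, and Step 2 gives
\[
H\circ\psi=E_0\circ\ph_1^{-1}\circ\chi\le E_1\circ\chi=|x|^2/2 .
\]
This completes the proof of Theorem \ref{core}.
\qed

\section{Proof of Theorem \ref{pinching} and Corollary \ref{firey}}

\subsection{Proof of Theorem \ref{pinching}}

We may rescale $K$ so that $c_{\EHZ}(K)=\pi$. Then $K=\{H_K\le1/2\}$, and we have to show $c_{\Gr}(K)\ge\pi$.

First we check that $H_K$ satisfies the invariance and Hessian conditions for one of the triples in Lemma \ref{triples}. This is clear in the cases (ii), (iii) and (iv). In the case (i), $K$ contains the ball of radius $(3m/2)^{-1/2}$ and is contained in the ball of radius $m^{-1/2}$. Monotonicity of the capacity gives $2/3\le m\le1$. If $m\le8/9$, then $2/3\le\nabla^2H_K\le4/3$. Otherwise $8/9\le\nabla^2H_K\le3/2$. From now on, $(N,m,\kappa)$ denotes the triple just found.

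Let $H_\ep$ be the convolution of $H_K$ with a smooth radial probability density supported in the ball of radius $\ep$. Then $H_\ep$ is smooth, invariant under $e^{2\pi J/N}$, and satisfies
\[
m\le\nabla^2H_\ep\le\kappa,\qquad H_K\le H_\ep\le H_K+\kappa\ep^2/2 .
\]
Let $H:=H_\ep-\kappa\ep^2/2$. Since $H\le H_K$, we have $H^*\ge H_K^*$, so $H$ satisfies (C). By Theorem \ref{core} there is a symplectomorphism $\psi$ with
\[
H_K(\psi(x))\le H(\psi(x))+\kappa\ep^2/2\le(|x|^2+\kappa\ep^2)/2 .
\]
Thus $\psi$ maps the ball of radius $(1-\kappa\ep^2)^{1/2}$ into $K$. Letting $\ep\to0$, we obtain $c_{\Gr}(K)\ge\pi$. The inequality (\ref{weak}) follows because symplectic embeddings preserve volume.
\qed

\subsection{Proof of Corollary \ref{firey}}

Let $c:=c_{\EHZ}(L_r)$. Since $h_{L_r}^2=h_L^2+r^2|\xi|^2$ and $\av|\xi|^2\ge2Q(\xi)$, the formula (\ref{clarke}) gives $c\ge c_{\EHZ}(L)+\pi r^2$.

Next, test (\ref{clarke}) on the loops $\xi(t)=e^{Jt}\theta$ and integrate over $\theta\in S^{2n-1}$. This gives
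\[
c\le\pi\Big(r^2+\int_{S^{2n-1}}h_L^2\,d\theta\Big)\le\frac{13}{12}\pi r^2 .
\]
The function $H_{L_r}^*=\pi h_{L_r}^2/2c$ satisfies $\nabla^2H_{L_r}^*\ge\pi r^2/c\ge12/13$. By Legendre duality, $\nabla^2H_{L_r}\le13/12$. Hence Theorem \ref{pinching} (iii) applies.
\qed

\section{Proof of Theorem \ref{polar}}

Let us call $\xi:S^1\to\R^{2n}$ a \textit{test loop} if it is a step function with $\xi(t+\pi)=-\xi(t)$. Every test loop has mean zero. Let $\mathcal V$ be the set of even convex functions $V:\R^{2n}\to\R$ such that
\begin{equation}\label{test}
\av V(\xi)\ge|Q(\xi)|\qquad\text{for every test loop }\xi .
\end{equation}
Taking $\xi=0$, we see that $V\ge V(0)\ge0$ for every $V\in\mathcal V$.

\begin{prop}\label{functional}
Every $V\in\mathcal V$ satisfies $\int_{\R^{2n}}e^{-V}\le(2\pi)^n$.
\end{prop}

Let us first deduce Theorem \ref{polar}. Replacing $K$ by $(K-K)/2$ preserves $w_K$, and by (\ref{BM}) it does not decrease $c_{\EHZ}$. Thus we may assume $K=-K$, so that $w_K=2h_K$. By (C) and time reversal, $H_K^*\in\mathcal V$. Integration in polar coordinates gives
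\[
\int_{\R^{2n}}e^{-H_K^*}=(2\pi)^n\Big(\frac{c_{\EHZ}(K)}\pi\Big)^n\int_{S^{2n-1}}h_K^{-2n}\,d\theta .
\]
Hence Proposition \ref{functional} implies (\ref{affine_width}). The second assertion follows from
\[
\vol(K^\circ)=\frac{\pi^n}{n!}\int_{S^{2n-1}}h_K^{-2n}\,d\theta .
\]
Equality holds for balls, and both sides of (\ref{affine_width}) are invariant under linear symplectic maps. It remains to prove Proposition \ref{functional}.

\subsection{Symmetrization along a Lagrangian subspace}

Let $F\subset\R^{2n}$ be a Lagrangian subspace. We write points of $\R^{2n}=F\oplus JF$ as $(u,v)$, and set $r_F(u,v):=(u,-v)$. For $V\in\mathcal V$, let
\[
V^F(u,v):=\inf_{\eta\in F}\frac{V(u+\eta,v)+V(u-\eta,-v)}2 .
\]

\begin{lem}\label{symmetrization}
\begin{enumerate}
\item[(i):] $V^F\in\mathcal V$.
\item[(ii):] $\int e^{-V^F}\ge\int e^{-V}$.
\item[(iii):] $V^F\le(V+V\circ r_F)/2$. If equality holds everywhere, then $V\circ r_F=V$.
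\end{enumerate}
\end{lem}

\begin{proof}
(i): The function $V^F$ is finite, even and convex. Since $F$ and $JF$ are Lagrangian, $Q$ vanishes on loops with values in either of them. Hence $Q(u,v)$ is bilinear in the pair of loops $(u,v)$.

Let $(u,v)$ be a test loop and $\ep>0$. Choose a step function $\eta:[0,\pi)\to F$ which attains the infimum defining $V^F(u(t),v(t))$ up to $\ep$. Extend it by $\eta(t+\pi)=-\eta(t)$. Since $V$ is even, the extension has the same property. Both $(u+\eta,v)$ and $(u-\eta,-v)$ are test loops, so (\ref{test}) gives
\[
\av V^F(u,v)+\ep\ge\frac{|Q(u+\eta,v)|+|Q(u-\eta,v)|}2\ge|Q(u,v)| .
\]

(ii): Fix $v$. By definition,
\[
V^F\Big(\frac{u_1+u_2}2,v\Big)\le\frac{V(u_1,v)+V(u_2,-v)}2\qquad(\forall u_1,u_2\in F).
\]
The Pr\'ekopa-Leindler inequality gives
\[
\int_Fe^{-V^F(u,v)}du\ge\Big(\int_Fe^{-V(u,v)}du\int_Fe^{-V(u,-v)}du\Big)^{1/2}.
\]
The two integrals on the right are equal because $V$ is even. Integrating over $v$ proves (ii).

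(iii): The inequality follows by taking $\eta=0$. If equality holds everywhere, then $\eta=0$ is always a minimizer. Hence $\partial_uV(u,v)=\partial_uV(u,-v)$ whenever $V$ is differentiable at both points, which is the case almost everywhere. The locally Lipschitz function $V(u,v)-V(u,-v)$ is therefore independent of $u$. It vanishes at $u=0$ because $V$ is even.
\end{proof}

\subsection{Proof of Proposition \ref{functional}}

Let $\gamma$ be the standard Gaussian measure on $\R^{2n}$, and let $V\in\mathcal V$.

\textbf{Step 1.}
We reduce to the case $\int V\,d\gamma<\infty$. This holds for $V=H_K^*$, the only case needed for Theorem \ref{polar}. For general $V$, let $V_j$ be the supremum of the affine minorants of $V$ with slope at most $j$, and put
\[
\widetilde V_j:=\max\{V_j,\,|x|^2/2\}.
\]
These functions need not lie in $\mathcal V$, so instead of approximating $V$ we replace $\gamma$. Choose a probability measure with a positive, continuous, radial density which decays so fast that $V$ is integrable. Only these properties of $\gamma$ are used below, so we may assume $\int V\,d\gamma<\infty$.

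\textbf{Step 2.}
Consider the nonempty set
\[
\mathcal C:=\Big\{U\in\mathcal V\ \Big|\ \int e^{-U}\ge\int e^{-V},\ \int U\,d\gamma\le\int V\,d\gamma\Big\}.
\]
We show that $\mathcal C$ is compact for locally uniform convergence. Each $U\in\mathcal C$ is nonnegative, and $U(x)$ is at most the mean of $U$ over the unit ball centered at $x$. Hence the elements of $\mathcal C$ are uniformly bounded on compact sets. By convexity, every sequence in $\mathcal C$ has a locally uniformly convergent subsequence, and the limit lies in $\mathcal V$.

Now apply (\ref{test}) to the test loop which equals $x$ on $[0,\pi/2)$ and $x'$ on $[\pi/2,\pi)$. The corresponding closed curve is a parallelogram, and we obtain
\[
U(x)+U(x')\ge\frac\pi4|\omega(x,x')| .
\]
Taking $x'=Jx/|x|$ gives $U(x)\ge\pi|x|/4-C$, with $C$ independent of $U\in\mathcal C$. Thus $\int e^{-U}$ is continuous along convergent sequences in $\mathcal C$, by dominated convergence. The functional $\int U\,d\gamma$ is lower semi-continuous by Fatou's lemma. Hence $\mathcal C$ is compact, and $\int U\,d\gamma$ attains its minimum at some $U\in\mathcal C$.

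\textbf{Step 3.}
Let $F$ be any Lagrangian subspace. The measure $\gamma$ is invariant under $r_F$, so Lemma \ref{symmetrization} shows that $U^F\in\mathcal C$ and $\int U^Fd\gamma\le\int U\,d\gamma$. By minimality, equality holds. Since the functions involved are continuous, $U^F=(U+U\circ r_F)/2$ everywhere. By Lemma \ref{symmetrization} (iii), $U\circ r_F=U$.

The reflection $r_F$ anticommutes with $J$, so $r_{e^{Jt/2}F}\circ r_F=e^{Jt}$. It follows that $U$ is invariant under the circle action. Approximating the loop $\xi(t)=e^{Jt}x$ uniformly by test loops, we obtain
\[
U(x)=\av U(\xi)\ge Q(\xi)=|x|^2/2 .
\]
Therefore
\[
\int e^{-V}\le\int e^{-U}\le\int e^{-|x|^2/2}=(2\pi)^n .
\]
This proves Proposition \ref{functional}, and hence Theorem \ref{polar}.
\qed

\end{document}
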